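# Integrality of disc counts in Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya defined a superpotential with real coefficients that counts holomorphic discs on a Maslov zero Lagrangian $L$ in a symplectic Calabi–Yau threefold. We prove that it satisfies the Ooguri–Vafa multiple cover formula over $\mathbb Z[1/h]$, where $h$ is the order of the torsion subgroup of $H_1(L;\mathbb Z)$. This proves Fukaya's rationality conjecture, and it proves his integrality conjecture for integral homology spheres. Lens spaces in Stein threefolds show that $h$ has to be inverted.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic $6$-manifold with $c_1(M)=0$ in $H^2(M;\mathbb Q)$. As in [F1], $M$ may instead be convex at infinity; almost complex structures are then fixed outside a large compact set. Let $L\subset M$ be a closed connected oriented Lagrangian with vanishing Maslov class, and fix a spin structure on $L$. Any other relative spin structure changes the variables $q^\beta$ below only by a sign character [FOOO, §8.1].

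Let $J$ be a tame almost complex structure for which no nonconstant holomorphic sphere meets $L$. Let $G\subset H_2(M,L;\mathbb Z)$ be the monoid generated by the classes of stable $J$-holomorphic discs, and let $\mathfrak I$ be the maximal ideal of $\mathbb R[[G]]$. Fukaya's superpotential [F2], as a function of $x\in H^1(L)$, is obtained from a series
$$W_J=\sum_\beta N_\beta\,q^\beta\in\mathfrak I$$
by substituting $q^\beta=T^{\omega(\beta)}e^{\langle x,\partial\beta\rangle}$. Here $N_\beta$ is the real number $\mathfrak m^{\rm can}_{-1,\beta}$ of [F2, §5]. The main theorem of [F2] says that the critical values depend only on $(M,L,J)$. If $L$ is a rational homology sphere, the $N_\beta$ themselves are invariants.

Every element of $\mathfrak I$ has a unique expansion
$$\sum_\beta N_\beta q^\beta=\sum_\beta o_\beta\operatorname{Li}_2(q^\beta),\qquad\text{that is,}\qquad N_\beta=\sum_{d\beta'=\beta}\frac{o_{\beta'}}{d^2}.$$
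We call the series *$R$-integral* if all $o_\beta$ lie in the ring $R$. For rational homology spheres, Fukaya conjectured that $N_\beta\in\mathbb Q$ and that $o_\beta\in\mathbb Z$ [F2, Conjectures 8.1 and 8.2]. The second conjecture is the disc case of the integrality predicted by Ooguri and Vafa [OV].

**Previous results.** The most general construction of genus zero open invariants is due to Hirschi and Hugtenburg [HH]. It is real-valued, and rationality or algebraicity is stated there as an expectation. Haney [Ha] obtains rational invariants under regularity hypotheses, which hold for example for monotone Lagrangians. Iacovino [Ia] proposed a different definition over $\mathbb Q$. Welschinger [We] defined invariants in dimension six using linking numbers and point constraints. Integrality is known where the counts can be computed, for example for toric branes [Yu] and, through mirror symmetry and away from small primes, for the real quintic [PSW, SV]. I know of no earlier integrality theorem for general $(M,L)$.

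**Theorem A.** *Let $L$ be a rational homology sphere and $h=|H_1(L;\mathbb Z)|$. For every $J$ as above, $W_J$ is $\mathbb Z[1/h]$-integral. In particular all $N_\beta$ are rational, and all $o_\beta$ are integers if $L$ is an integral homology sphere.*

When $b_1(L)>0$, the series $W_J$ depends on a choice of coordinates. Call two series *equivalent* if they differ by an automorphism
$$q^\beta\mapsto q^\beta\exp\langle v,\partial\beta\rangle,\qquad v\in H^1(L;\mathbb R)\otimes\mathfrak I. \tag{1}$$
These automorphisms form a group. They are changes of the coordinate $x$, so they preserve critical values.

**Theorem B.** *Let $L$ be arbitrary and $h=|\operatorname{Tors}H_1(L;\mathbb Z)|$. For $J$ in a residual set, $W_J$ is equivalent to a $\mathbb Z[1/h]$-integral series. Consequently, over the complex Novikov field, the superpotential has finitely many critical values on the torus where the $y_i=e^{x_i}$ have valuation zero, and all their coefficients lie in one number field.*

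Algebraic disc counts were predicted by Walcher [Wa].

**Theorem C.** *Every lens space $L(p,k)$ is a Lagrangian in some Stein Calabi–Yau threefold, equipped with a Kähler form, in such a way that some $o_\beta$ equals $\pm1/p$.*

Thus Conjecture 8.2 fails for general rational homology spheres, and the ring in Theorem A cannot be made smaller. These examples are convex at infinity, not closed.

The proof adapts the cluster method of Ionel and Parker [IP] (see also [DIW]). Clusters of discs do not contribute additively, because their boundaries link. We show that they interact through the framing transformation, which preserves integrality. This reduces the failure of integrality in each degree to one universal constant in $\mathbb R/\mathbb Z$. We show that this constant vanishes by moving a Lagrangian sphere across a line in the quintic. No multiple cover of a disc has to be computed.

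## 2. The potential as a sum over trees

### 2.1. What we use from Fukaya's construction

Fix $E>0$, and write $\equiv$ for equality modulo terms of area $>E$. Fukaya's constructions are homogeneous in $\beta$, and we record $\beta$ rather than only its area.

**(a)** [F1, §§3–7; F2, §4]. The moduli spaces $\mathcal M_k(\beta)$ of stable discs with $k\ge0$ boundary marked points and $\omega(\beta)\le E$ carry Kuranishi structures and arbitrarily small transversal continuous families of multisections. For $\beta\ne 0$ these are pulled back from $\mathcal M_0(\beta)$. They respect the description of the boundary by fibre products, and they make each evaluation map a submersion on the zero set. We call such a choice a *perturbation*.

A perturbation defines, modulo area $>E$, an inhomogeneous cyclic $A_\infty$ algebra $(\mathfrak m_{k,\beta})_{k\ge-1}$ on $\Omega^*(L)$ whose $\beta=0$ part is the de Rham algebra. Fukaya's untruncated algebra is pseudo-isotopic to it modulo area $>E$.

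**(b)** [F2, Proposition 4.1, Theorems 3.1, 5.1, 6.1]. Suppose that no sphere of area $\le E$ meets $L$ along a path $J_t$. Then any perturbations at the two ends give pseudo-isotopic algebras. On a rational homology sphere, pseudo-isotopic algebras have the same numbers $\mathfrak m^{\rm can}_{-1,\beta}$.

**(c)** [F2, Theorem 1.3]. For a rational homology sphere and an arbitrary path,
$$W_{J_1}-W_{J_0}=\sum_{\alpha\in H_2(M)}n(\alpha)\,q^\alpha .$$
Here $n(\alpha)$ is the intersection number of $L$ with the virtual $3$-chain swept out by the $J_t$-spheres of class $\alpha$.

The constructions in (a) and (b) take place in arbitrarily small neighbourhoods of the moduli spaces. They use $\omega$ only for compactness and to order an induction. They therefore apply to an open manifold whenever the moduli spaces involved are compact. If $U\subset M$ is open and the discs of area $\le E$ contained in $U$ form a compact set, then a sufficiently small perturbation for $M$ restricts to one for $U$.

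### 2.2. The tree formula

Since $\mathcal M_0(\beta)$ has virtual dimension zero, a perturbation defines a finite signed measure $\mu_\beta$ on its zero set. In a chart, this measure is the product of the weight of the branch, the partition of unity and the volume form of the parameter space. A point $u$ of the zero set is a map close to a stable disc, with a boundary loop $\partial u$ in $L$.

Away from the corners, the zero set in $\mathcal M_k(\beta)$ fibres over that in $\mathcal M_0(\beta)$. The fibre is the space of cyclically ordered $k$-tuples on the boundary circle. Integrating over it, as in [F1, Lemma 13.1], gives for every $1$-form $b$
$$\mathfrak m_{-1,\beta}=\int d\mu_\beta,\qquad \langle\mathfrak m_{k-1,\beta}(b,\dots,b),b\rangle=\frac1{(k-1)!}\int\Big(\oint_{\partial u}b\Big)^k d\mu_\beta(u). \tag{2}$$

Let $\mathcal T_m$ be the set of trees with vertex set $\{1,\dots,m\}$. For a symmetric function $\lambda$ on pairs of disjoint loops, put
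$$W^\lambda=\sum_{m\ge1}\frac1{m!}\sum_{\tau\in\mathcal T_m}\ \sum_{\beta_1,\dots,\beta_m\ne0}q^{\beta_1+\dots+\beta_m}\int\prod_{ij\in\tau}\lambda(\partial u_i,\partial u_j)\prod_j d\mu_{\beta_j}(u_j). \tag{3}$$
Let $\lambda_H(\gamma,\gamma')$ be the integral over $\gamma\times\gamma'$ of the kernel of the Hodge propagator. On rationally null-homologous cycles this is the linking number $\operatorname{lk}$. We fix the universal sign convention for linking and intersection numbers accordingly.

**Lemma 2.1.** *The algebra in (a) satisfies $\sum\mathfrak m^{\rm can}_{-1,\beta}q^\beta\equiv W^{\lambda_H}$.*

*Proof.* By [F2, Definition 5.3], the left side is a sum over ribbon trees, weighted by $1/|\mathrm{Aut}|$, with operations at the vertices and propagators on the edges. Rewrite it as a sum over labelled trees together with a cyclic order at each vertex.

All inputs are $1$-forms. Hence a vertex with $\beta=0$ contributes zero after summing over cyclic orders. At any other vertex, polarising (2) shows that the sum over cyclic orders is $\int\prod_j\oint_{\partial u}b_j\,d\mu_\beta$.

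Fubini's theorem now gives (3). It applies because the kernel is $O(\mathrm{dist}^{-2})$, hence integrable in dimension three, and the evaluation maps are submersions. So the absolute integral can be bounded one vertex at a time, starting from the leaves. Submersivity also shows that almost every pair of loops is disjoint. ∎

Formulas of this shape appear in [Ia, We, Ch].

### 2.3. Local potentials

An *$n$-tube* is a contractible open $6$-manifold $U$, with a properly embedded oriented spin open solid torus $L_U$ and an almost complex structure $J$, such that:

* $J$ is tamed by a symplectic form for which $L_U$ is a Maslov zero Lagrangian and a generator of $H_2(U,L_U)\cong\mathbb Z$ has positive area;
* the moduli spaces of stable discs of degrees $1,\dots,n$ are compact.

The degree is measured against that generator. A tube contains no nonconstant holomorphic sphere.

Choose an embedding $\iota:L_U\to S^3$ preserving the orientation and the spin structure. One exists because a meridional twist exchanges the two spin structures of a solid torus. Formula (3) with $\lambda=\operatorname{lk}\circ\,\iota$ defines the *local potential*
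$$f_U(z)\in z\mathbb R[z]/(z^{n+1}).$$

**Lemma 2.2.** *For fixed $\iota$, the series $f_U$ is independent of the perturbation. It is constant along any path $J_t$ whose parametrised moduli spaces of degree $\le n$ are compact.*

*Proof.* Compose all evaluation maps with $\iota$. Fibre products over $L_U$ and over $S^3$ coincide. So (a) and (b) give algebras and pseudo-isotopies on $\Omega^*(S^3)$. Apply (b) and Lemma 2.1. ∎

## 3. Framing and linking

For $f=\sum_{e\ne0}f_ez^e\in\mathbb R[[z_1,\dots,z_r]]$ and a symmetric matrix $B$, put
$$\mathsf T_Bf=\sum_{m\ge1}\frac1{m!}\sum_{\tau\in\mathcal T_m}\ \sum_{e^1,\dots,e^m}\ \prod_{ij\in\tau}(e^i\cdot Be^j)\prod_j f_{e^j}z^{e^j}.$$
This is the tree expansion of the framing transformation
$$\mathsf T_Bf(z)=f(y)-\tfrac12\,p\cdot Bp,\qquad p_i=y_i\,\partial f/\partial y_i,\qquad z_i=y_ie^{-(Bp)_i}.$$

We use the integrality of framing, due to Schwarz, Vologodsky and Walcher [SVW]; its quantum version is in [KS, §6.1].

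> If $f$ is $\mathbb Z$-integral and $B$ is a symmetric integer matrix, then $(\mathsf T_Bf)\big((-1)^{B_{11}}z_1,\dots,(-1)^{B_{rr}}z_r\big)$ is $\mathbb Z$-integral.

**Lemma 3.1.** *Let $R\subset\mathbb Q$ be a subring, and let $B$ have entries in $R$ and diagonal entries in $2R$. If $o_{e'}(f)\in R$ for all $e'\le e$ (componentwise), then $o_e(\mathsf T_Bf)\in R$.*

*Proof.* The number $o_e(\mathsf T_Bf)$ is a polynomial with rational coefficients in the $o_{e'}(f)$ with $e'\le e$, the $B_{ij}$ with $i<j$, and the $B_{ii}/2$. By the quoted theorem it takes integer values at integer points. By continuity it takes $p$-adic integer values at $p$-adic integer points. Apply this to every prime $p$ that is not invertible in $R$. ∎

Call a framing of a knot in a spin $3$-manifold *even* if it induces the bounding spin structure on the knot. Seifert framings in $S^3$ are even.

An *$R$-linking form* on an oriented spin $3$-manifold is a symmetric biadditive $R$-valued function $\lambda$ on pairs of disjoint $1$-cycles such that:

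* $\lambda(\partial S,\gamma)=S\cdot\gamma$ for $2$-chains $S$;
* $\lambda(K,K^+)\in2R$ whenever $K^+$ is the push-off of a knot $K$ along an even framing.

Let $L$ be closed and $h=|\operatorname{Tors}H_1(L;\mathbb Z)|$. Choose disjoint evenly framed knots $k_i$ representing a basis of $H_1(L)/\mathrm{Tors}$. Let $a_i(\gamma)$ be the coordinates of a cycle $\gamma$ in this basis, and put $\gamma^\circ=\gamma-\sum a_i(\gamma)k_i$.

**Lemma 3.2.** *The formula $\lambda(\gamma,\gamma')=\operatorname{lk}(\gamma^\circ,\gamma'^\circ)$, with the $k_i$ pushed off along their framings in the second argument, defines a $\mathbb Z[1/h]$-linking form on $L\setminus\bigcup k_i$.*

*Proof.* The cycle $h\gamma^\circ$ bounds, so the values lie in $h^{-1}\mathbb Z$. Only the parity condition needs proof, and only for odd $h$.

The total self-linking of a null-homologous framed link agrees modulo $2$ with its class in $\Omega_1^{\rm spin}=\mathbb Z/2$. Indeed, both vanish for the framing given by a Seifert surface, and each added twist changes both by one. Represent $hK^\circ$ by parallel copies of $K$ and the $k_i$. All components are evenly framed, so the total self-linking $h^2\lambda(K,K^+)$ is even. ∎

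For a rational homology sphere, this form is simply $\operatorname{lk}$.

## 4. Decomposition into clusters

### 4.1. Good almost complex structures

A disc is *simple* if its injective points are dense. For any $J$, Lazzarini's theorem [La] says that the image of a nonconstant disc is a finite union of images of simple discs. Their classes, with positive multiplicities, add up to the class of the original disc.

Call $J$ *good* if:

1. every simple disc is regular and embedded, and meets $L$ exactly along its boundary;
2. distinct simple discs are disjoint;
3. no nonconstant sphere meets $L$ or a simple disc.

Good structures form a residual set, by standard transversality for simple curves and their jets [MS, La, Ze]. Simple curves have index zero, so each forbidden incidence has negative expected dimension. This dimension is $-1$ for a boundary crossing or an interior point on $L$, and at most $-2$ otherwise. In applying transversality to condition 2, note that neither of two distinct discs satisfying condition 1 can contain the other.

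For good $J$ there are countably many simple discs, which we identify with their images. The image of every nonconstant stable disc is one of them.

### 4.2. A model neighbourhood

In $\mathbb C\times\mathbb C^2$, with coordinates $(\zeta,w)$, put
$$D=\{|\zeta|\le1,\ w=0\},\qquad F_\zeta=\bar\zeta\mathbb R\oplus\mathbb R,\qquad L_0=\{|\zeta|=1,\ w\in F_\zeta\}.$$
The closed form $\omega_{\rm std}+\frac12d\big(|w_1|^2\operatorname{Im}(\bar\zeta\,d\zeta)\big)$ vanishes on $L_0$ and is standard along $D$. Near $D$ it therefore tames any almost complex structure that equals $i$ at the points of $D$. Fix an orientation and a spin structure on $L_0$, and let $U_r$ be the open $r$-neighbourhood of $D$.

**Lemma 4.1.** *Let $C$ be a simple disc for a good $J$. There is a diffeomorphism of germs $(M,L,C)\cong(\mathbb C^3,L_0,D)$ that preserves the orientation and spin structure of the Lagrangian and is complex linear at the points of $C$.*

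*Proof.* Choose a complex splitting $TM|_C=TC\oplus N$ with $TL|_{\partial C}=T\partial C\oplus F'$ and $F'\subset N$. The pair $(N,F')$ has rank $2$ and Maslov index $-2$, so it is isomorphic to $(\mathbb C^2,F)$ [MS, Appendix C]. The exponential map of a metric for which $L$ is totally geodesic, applied over a slight extension of $C$, gives the diffeomorphism.

A loop in $O(2)$ acting on $F$ complexifies to a loop in $GL_2(\mathbb C)$ of constant determinant, which extends over $D$. A constant reflection reverses the orientation of $L_0$, and a full rotation exchanges its two spin structures. So both can be matched. ∎

For a disc $u$ in the model, write $\|u\|=\max\operatorname{dist}(u(\cdot),D)$. Given $n$, say that $r$ *isolates* $J$ if no nonconstant stable disc of degree $\le n$ has $\|u\|=r$. By Gromov compactness this is an open condition on $J$, and it makes $U_r$ an $n$-tube. By Lazzarini's theorem it suffices to test it on simple discs. For good $J$, all but countably many small $r$ are therefore isolating.

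If $D$ is a regular $J$-disc, it is the only disc of degree one in $\overline U_r$ for small $r$. Otherwise other such discs would converge to $D$ without bubbling, whereas $D$ is isolated.

Hence, for good $J$, every simple disc $C$ has arbitrarily small neighbourhoods that are $n$-tubes in which $C$ is the only disc of degree one. We call these *thin tubes* around $C$.

### 4.3. The decomposition

Let the ambient space be either $(M,L)$ or a tube, with $J$ good and with the moduli spaces of area $\le E$ compact. Let $\lambda$ be an $R$-linking form defined on an open set containing the boundaries of all discs.

Let $Z$ be the set of nonempty unions $c=C_1\sqcup\dots\sqcup C_r$ of simple discs with $\omega(c)=\sum\omega(C_i)\le E$. For each $c$, choose pairwise disjoint thin $\lfloor E/\omega(C_i)\rfloor$-tubes $U_i\supset C_i$ whose solid tori lie in the domain of $\lambda$. Choose also embeddings $\iota_i$ as in §2.3.

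There is a symmetric matrix $B$ such that, for disjoint loops $\gamma\subset L_{U_i}$ and $\gamma'\subset L_{U_j}$ of degrees $d$ and $d'$,
$$\lambda(\gamma,\gamma')=dd'B_{ij}+\begin{cases}\operatorname{lk}(\iota_i\gamma,\iota_i\gamma')&i=j,\\0&i\ne j.\end{cases} \tag{4}$$
Indeed, $\lambda$ minus the last term is biadditive and vanishes when either cycle bounds in its solid torus. The entries of $B$ lie in $R$. Moreover $B_{ii}=\lambda(\partial C_i,\partial C_i^+)$ for the framing pulled back from the Seifert framing by $\iota_i$. That framing is even, so $B_{ii}\in2R$.

Define $P_c$ from the series
$$\mathsf T_B\big(f_{U_1}(z_1)+\dots+f_{U_r}(z_r)\big)$$
by keeping the monomials divisible by $z_1\cdots z_r$ and substituting $z_i=q^{[C_i]}$. It is well defined modulo area $>E$. Both operations preserve $R$-integrality.

**Proposition 4.2.** *There are integers $k_c$, almost all zero, such that*
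$$W^\lambda\equiv\sum_c k_cP_c$$
*for every sufficiently small perturbation. Moreover $k_c=1$ for every $c$ of minimal area.*

*Proof.* Give $Z$ the Hausdorff topology. It is compact, being the image of the compact space of tuples of stable discs of total area $\le E$. The function $\omega$ takes finitely many values on $Z$.

Let $O(c)\subset Z$ consist of those $c'$ that lie in $\bigcup U_i$ and meet every $U_i$. This set is open. It is also compact, because the moduli spaces of the tubes are compact. Since the tubes are thin,
$$c'\in O(c),\ c'\ne c\quad\Longrightarrow\quad\omega(c')>\omega(c). \tag{5}$$

Let $\phi:Z\to\mathbb Z$ be locally constant and nonzero. By (5), the points of minimal area in its support form a closed discrete set, which is therefore finite. Subtracting $\phi(c)\mathbf 1_{O(c)}$ for each of these points raises the minimal area of the support. Starting from $\phi=1$, the process terminates and gives
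$$1=\sum_c k_c\mathbf 1_{O(c)}. \tag{6}$$

Only finitely many tubes occur in (6). The discs contained in each of them form an open and closed subset of the moduli spaces, and these subsets generate a finite partition. For a small perturbation, the zero sets and their measures split according to this partition. The part belonging to a tube is the zero set of a perturbation for that tube.

Insert (6) into (3). The term of $c$ is the sum over trees whose vertices are discs in the $U_i$, with every $i$ occurring. Expand each edge into the two terms of (4), and contract the edges carrying the term $\operatorname{lk}$. Each contracted subtree lies in one $U_i$, and the sum over these subtrees is $f_{U_i}$. The remaining edges between a subtree of total degree $d$ in $U_i$ and one of total degree $d'$ in $U_j$ have total weight $dd'B_{ij}$. The result is $P_c$. ∎

## 5. Local integrality

**Theorem 5.1.** *For every $n$-tube $U$ with good $J$, and every $\iota$, the series $f_U$ is $\mathbb Z$-integral modulo $z^{n+1}$.*

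We argue by induction on $n$. The discs of degree one are regular, finite in number and without automorphisms, so $o_1$ is their signed count. This settles $n=1$.

Let $n\ge2$, and assume the theorem for all smaller values. Then $o_1,\dots,o_{n-1}$ are integers. Put
$$\Delta(U,J)=(o_1,\ o_n\bmod\mathbb Z)\in\mathbb Z\oplus\mathbb R/\mathbb Z .$$
We must show that the second component vanishes.

### Step 1. Only discs of degree one contribute to $\Delta$

Apply Proposition 4.2 in $U$, with $\lambda=\operatorname{lk}\circ\,\iota$ and $R=\mathbb Z$, up to degree $n$.

Suppose that $c$ is not a single disc of degree one, and let $d_i$ be the degrees of its components. A monomial $z^e$ contributing to $P_c$ has all $e_i\ge1$ and $\sum e_id_i\le n$. Hence all $e_i<n$. By induction and Lemma 3.1, $P_c$ is integral.

If $c=C$ is a single disc of degree one, with thin tube $U_C$, write $f_{U_C}=g+o_n(f_{U_C})z^n$ with $g$ integral. Then $P_c=\mathsf T_Bg+o_n(f_{U_C})z^n$ modulo $z^{n+1}$, and $\mathsf T_Bg$ is integral. Therefore
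$$\Delta(U,J)=\sum_{\deg C=1}\Delta(U_C,J). \tag{7}$$

The embeddings used on the two sides can be chosen independently, so $\Delta$ does not depend on $\iota$. Comparing two thin tubes around $C$ with a third one inside both shows that
$$\Delta(C,J):=\Delta(U_C,J)$$
depends only on the germ along $C$. Its first component is $\pm1$.

The same proof gives (7) for a closed pair with $L\cong S^3$ and $H_2(M,L)\cong\mathbb Z$, with $W_J$ in place of $f_U$.

### Step 2. A conservation law

In Steps 2–4 we work in the model of §4.2.

**Lemma 5.2.** *Let $J_0$ be tame near $\overline U_\rho$, and suppose that $D$ is its only disc of degree one in $\overline U_\rho$. Then the sum*
$$\Delta_{\rm tot}(J)=\sum_{C\subset U_\rho,\ \deg C=1}\Delta(C,J)$$
*is the same for all good $J$ in a $C^\infty$-neighbourhood of $J_0$.*

*Proof.* By compactness, $J_0$ has a connected open neighbourhood $\mathcal N$ such that, for $J\in\mathcal N$, all discs of degree one in $\overline U_\rho$ lie in $U_{\rho/2}$.

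Suppose that $r\in(\rho/2,\rho)$ isolates some $J_1\in\mathcal N$. Then it isolates all $J$ in a connected neighbourhood of $J_1$. For good $J$ in that neighbourhood, (7) gives $\Delta_{\rm tot}(J)=\Delta(U_r,J)$, which is constant by Lemma 2.2. Good structures are dense. So it suffices to join any two good structures in $\mathcal N$ by a path each of whose points has an isolating radius in $(\rho/2,\rho)$.

Start with a generic path $J_t$. Its parametrised moduli space of somewhere injective discs in $U_\rho$ is a second countable $1$-manifold, on which $\|u\|$ is locally Lipschitz. By Banach's indicatrix theorem, almost every level set of $\|u\|$ is countable. Choose such a level $r_1\in(\rho/2,\rho)$ that also isolates both endpoints. The set $I\subset(0,1)$ of times at which $r_1$ does not isolate $J_t$ is then countable.

Now perturb the path only outside $\overline U_{r_1}$, keeping its endpoints fixed. This does not change $I$. A simple disc with $r_1<\|u\|<\rho$ has an injective point in the region of perturbation. So for each fixed $t\in I$, a residual set of perturbations makes all such $J_t$-discs regular. By Baire's theorem, one perturbation does this for all $t\in I$.

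For $t\in I$ there are then only countably many such discs, so some $r\in(r_1,\rho)$ isolates $J_t$. For $t\notin I$, the radius $r_1$ does. ∎

### Step 3. Reduction to linear operators

Let $J_0$ equal $i$ at the points of $D$. The normal deformation operator of $D$ has the form
$$\bar\partial+A:\ W^{1,p}(D;\mathbb C^2,F)\to L^p(D;\mathbb C^2),\qquad A\in C^\infty(D,\operatorname{End}_{\mathbb R}\mathbb C^2),\quad p>2 .$$
It has index zero, and $D$ is regular exactly when it is invertible. We then call $A$ *regular*.

Suppose that $A$ is regular. Every $J$ near $J_0$ has exactly one disc $C_J$ of degree one near $D$. By Lemma 5.2, $\Delta(C_J,J)$ has the same value for all good $J$ near $J_0$. Denote this value by $\Delta(J_0)$. It is locally constant in $J_0$, and it equals $\Delta(D,J_0)$ if $J_0$ is good.

Take two such structures with the same $A$, and interpolate linearly between their Cayley transforms $(J+i)^{-1}(J-i)$. These transforms vanish along $D$, and $A$ depends linearly on their first normal derivatives. So $A$ is constant along the interpolation, and $D$ remains regular. Hence $\Delta(J_0)$ depends only on $A$, and we write $\Delta(A)$.

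Every $A$ occurs. For a smooth $\mathbb C^2$-valued function $\nu(\zeta,w)$, put
$$J_\nu(a,v)=(ia,\ iv+2i\bar a\,\nu),\qquad(a,v)\in\mathbb C\times\mathbb C^2 .$$
The coordinate $\zeta$ is $J_\nu$-holomorphic. So the discs of degree one are exactly the graphs of the solutions of
$$\partial_{\bar\zeta}w+\nu(\zeta,w)=0,\qquad w(\zeta)\in F_\zeta\ \text{ for }|\zeta|=1. \tag{8}$$
Taking $\nu=Aw$, extended smoothly beyond $|\zeta|\le1$, shows that $\Delta(A)$ is defined and locally constant on the set of all regular $A$.

### Step 4. Crossing a wall changes the sign of $\Delta(A)$

Suppose that $\bar\partial+A$ has a kernel of dimension $k\ge1$. Identify the cokernel with the $L^2$-annihilator of the image. Near $A$, the locus where the kernel has dimension $k$ is the zero set of a smooth map to $\operatorname{Hom}(\ker,\operatorname{coker})$ with derivative
$$A'\longmapsto\Big((\kappa,\eta)\mapsto\int_D\langle\eta,A'\kappa\rangle\Big). \tag{9}$$

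By unique continuation, nonzero elements $\kappa$ and $\eta$ of the kernel and cokernel are nonzero on dense open sets. Fixing $\kappa\ne0$ and varying $\eta$ shows that (9) has rank at least $k$. Thus the locus $k=1$ is a smooth hypersurface, the *wall*, and the locus $k\ge2$ lies in a countable union of submanifolds of codimension two. Any two regular $A$ are therefore joined by a path that avoids the latter locus and crosses the wall transversally finitely many times.

Let $A$ lie on the wall, with kernel and cokernel spanned by $\kappa$ and $\eta$. Consider
$$\nu_t(\zeta,w)=Aw+\big(\langle\kappa(\zeta),w\rangle^2-t\big)\,\eta(\zeta).$$
By elliptic estimates, $C^0$-small solutions of (8) are $W^{1,p}$-small when $t$ is small. Lyapunov–Schmidt reduction writes them as $w=x\kappa+O(x^2+|t|)$, where $x\in\mathbb R$ solves
$$\alpha x^2-\alpha't+O(|x|^3+|xt|+t^2)=0,\qquad\alpha=\int|\kappa|^4|\eta|^2>0,\quad\alpha'=\int|\eta|^2>0 .$$
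For $t=0$ the only small solution is $w=0$, so Lemma 5.2 applies to $J_{\nu_0}$. For small $t<0$ there is no small solution. For small $t>0$ there are exactly two,
$$w_\pm=\pm\sqrt{\alpha't/\alpha}\;\kappa+O(t).$$

Their normal operators are given by $A_\pm=A+2\langle\kappa,w_\pm\rangle\langle\kappa,\cdot\rangle\,\eta$. The functional (9) takes the values $\pm2\sqrt{\alpha\alpha't}+O(t)$ on $A_\pm-A$. Hence $A_+$ and $A_-$ are regular and lie on opposite sides of the wall.

Translation by $-w_\pm$ preserves $L_0$, with its orientation and spin structure, and moves the corresponding disc to $D$. So for good $J$ close to $J_{\nu_t}$, the sum $\Delta_{\rm tot}(J)$ equals $\Delta(A_+)+\Delta(A_-)$ if $t>0$, and it equals $0$ if $t<0$. Lemma 5.2 gives
$$\Delta(A_+)=-\Delta(A_-).$$

Together with Lemma 4.1, this shows that there is a universal constant $\delta\in\mathbb R/\mathbb Z$ with $\Delta(C,J)=\pm(1,\delta)$ for every simple disc of every good $J$. By (7),
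$$o_n= o_1\,\delta\quad\text{in }\mathbb R/\mathbb Z. \tag{10}$$
For good $J$, this holds for every $n$-tube and for every closed pair with $L\cong S^3$ and $H_2(M,L)\cong\mathbb Z$.

### Step 5. The constant $\delta$ vanishes

Let $M$ be a smooth quintic threefold containing a line $\Gamma$ with normal bundle $\mathcal O(-1)^{\oplus2}$. Since this bundle is negative, $\Gamma$ has a closed neighbourhood $V$ in which it is the only compact curve.

Choose a tame $J_*$ that equals the given complex structure on $V$ and is generic elsewhere. Every simple sphere other than $\Gamma$ leaves $V$, so by transversality it is disjoint from $\Gamma$. The nonconstant stable spheres of degree $\le n$ with image different from $\Gamma$ stay a positive distance from $\Gamma$. Otherwise a Gromov limit of such spheres would meet $\Gamma$ and hence lie in $\Gamma$, and the spheres would eventually lie in $V$.

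Let $L\subset M$ be a Lagrangian sphere, for example a vanishing cycle. Then $H_2(M,L)=\mathbb Z[\Gamma]$. After a Hamiltonian isotopy, $L$ meets $\Gamma$ in exactly one point, at which $TL\cap T\Gamma=0$. Let $\varphi_t$ be a Hamiltonian flow whose velocity at that point is not in $TL\oplus T\Gamma$.

Along the path $\varphi_t^*J_*$, with $|t|\le\epsilon$ and $\epsilon$ small, the only spheres of degree $\le n$ meeting $L$ could be covers of the line, provided the other spheres of degree $\le n$ miss $L$. We arrange this by a further generic perturbation of $J_*$ outside $V$; compactness then keeps these spheres away from $L$ for small $t$. The line crosses $L$ once, transversally. Extend the path slightly at both ends to good structures $J_\pm$, creating no further crossings in degree $\le n$.

By the Aspinwall–Morrison formula [AM, Vo], the $d$-fold covers of $\Gamma$ have virtual count $d^{-3}$. With one marked point they sweep out the cycle $d^{-2}[\Gamma]$. Hence (c) gives
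$$W_{J_+}-W_{J_-}=\pm\operatorname{Li}_2(q)\pmod{q^{n+1}} .$$
So $o_1$ changes by $\pm1$, while $o_n$ does not change. By (10), $\delta=0$. Applying (10) to tubes completes the induction and proves Theorem 5.1. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Fix $E$. By Gromov compactness, no sphere of area $\le E$ meets $L$ for any structure close to $J$. By (b), we may therefore replace $J$ by a good structure without changing $W_J$ modulo area $>E$.

By Lemma 2.1, $W_J\equiv W^{\rm lk}$. By Lemma 3.2, $\operatorname{lk}$ is a $\mathbb Z[1/h]$-linking form. Proposition 4.2 writes $W^{\rm lk}$ as an integer combination of series $P_c$. Each of these is $\mathbb Z[1/h]$-integral modulo area $>E$, by Theorem 5.1 and Lemma 3.1. Since $E$ is arbitrary, the theorem follows. ∎

### Proof of Theorem B

Let $J$ be good. Choose the knots $k_i$ of Lemma 3.2 disjoint from the countably many boundaries of simple discs, and let $\lambda$ be the resulting linking form.

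As above, $W^\lambda$ is $\mathbb Z[1/h]$-integral modulo area $>E$. By Proposition 4.2 and Lemma 2.2, it is the same for all sufficiently small perturbations. These truncations are therefore compatible as $E$ grows, and they define one $\mathbb Z[1/h]$-integral series $W\in\mathfrak I$. We show that $W_J$ is equivalent to $W$, first modulo area $>E$ and then in the limit.

*From $W^{\lambda_H}$ to $W^\lambda$.* Expanding and symmetrising $\lambda(\gamma,\gamma')=\lambda_H(\gamma^\circ,\gamma'^\circ)$ gives
$$(\lambda-\lambda_H)(\gamma,\gamma')=\sum_i\big(a_i(\gamma)\phi_i(\gamma')+a_i(\gamma')\phi_i(\gamma)\big).$$
The functions $\phi_i$ are bounded on the perturbed boundaries, because these stay away from the $k_i$.

Put $\lambda_t=(1-t)\lambda_H+t\lambda$ and $\partial_iq^\beta=a_i(\partial\beta)q^\beta$. Differentiating (3) and cutting the differentiated edge gives
$$\frac d{dt}W^{\lambda_t}=\sum_iv_{i,t}\,\partial_iW^{\lambda_t}.$$
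Here $v_{i,t}\in\mathfrak I$ is the tree sum with one vertex weighted by $\phi_i$. The derivation $\sum v_{i,t}\partial_i$ raises area, so it integrates order by order to an automorphism of the form (1).

*From $W^{\lambda_H}$ to $W_J$.* Let $(\mathfrak m^t,\mathfrak c^t)$ be the pseudo-isotopy in (a), starting at the algebra of our perturbation. Let $\Psi_t(b)$ be its superpotential on $1$-forms. Write $\mathfrak m^t(e^b)=\sum_{k\ge0}\mathfrak m^t_k(b,\dots,b)$, and similarly for $\mathfrak c^t$. The calculation in the proof of [F2, Theorem 3.1], before the Maurer–Cartan equation is used, gives
$$(\partial_t\Psi_t)(b)=\pm\langle\mathfrak c^t(e^b),\mathfrak m^t(e^b)\rangle\qquad\text{for every }b .$$

Let $\mathfrak f^t$ be the $A_\infty$ homomorphism from the canonical model, and put $b_t=\mathfrak f^t_*(x)$. Differentiating the tree sum for $\Psi^{\rm can}_t(x)$ at one vertex gives $\partial_t\Psi_t^{\rm can}(x)=(\partial_t\Psi_t)(b_t)$.

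By the homomorphism identity, $\mathfrak m^t(e^{b_t})$ depends linearly on $\mathfrak m^{{\rm can},t}(e^x)$, which is the gradient of $\Psi^{\rm can}_t$. Since $\mathfrak c^t$ has positive area,
$$\partial_t\Psi^{\rm can}_t=\sum_iv'_{i,t}\,\partial_{x_i}\Psi^{\rm can}_t\qquad\text{with }v'_{i,t}\in\mathfrak I[[x]].$$
Integrating gives $\Psi_1^{\rm can}(0)\equiv\Psi_0^{\rm can}(v)$ for some $v\in H^1(L;\mathbb R)\otimes\mathfrak I$. The left side is $W_J$. By (2) and the proof of Lemma 2.1, the right side is the image of $W^{\lambda_H}$ under (1).

*The limit.* Modulo area $>E$, the elements $v$ in (1) form a unipotent real algebraic group $\mathcal G_E$. Those carrying $W$ to $W_J$ form a nonempty coset of an algebraic subgroup, and such a subgroup is connected. For $E'\ge E$, the images of these cosets in $\mathcal G_E$ decrease, so they stabilise for dimension reasons. By the Mittag-Leffler criterion their inverse limit is nonempty. Thus $W_J$ is equivalent to $W$.

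*Critical values.* Write $\Lambda^K$ for the Novikov field with coefficients in $K$ and real exponents. The series $W$ defines an element $w$ of the affinoid algebra $\mathcal A=\Lambda^{\mathbb Q}\langle y_1^{\pm1},\dots,y_{b_1}^{\pm1}\rangle$, with the same critical values as the superpotential.

Let $\mathfrak p$ be one of the finitely many minimal primes over the Jacobian ideal of $w$. The domain $\mathcal A/\mathfrak p$ embeds in its completion at a smooth point, which is a power series ring over a finite extension of $\Lambda^{\mathbb Q}$. There $dw=0$, so $w$ is constant. Hence all critical values are roots of one nonzero polynomial over $\Lambda^{\mathbb Q}$.

The field $\Lambda^{\mathbb Q}$ is complete, with divisible value group and residue field $\mathbb Q$. Its finite extensions are therefore the fields $\Lambda^K$ with $K$ a number field. ∎

## 7. Proof of Theorem C

Let $\mathbb T=\{t\in(S^1)^3:t_1t_2t_3=1\}$, and let $\sigma$ be an automorphism of $\mathbb T$. Let $\mathbb T$ act by $(x,y)\mapsto(tx,\sigma(t)y)$ on
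$$H=\{x_1x_2x_3+y_1y_2y_3=1\}\subset\mathbb C^3\times\mathbb C^3 .$$
At each point of $H$, either all $x_i$ or all $y_i$ are nonzero, and the three weights of $\mathbb T$ on $\mathbb C^3$ positively span. So $\mathbb T_{\mathbb C}$ acts freely with closed orbits, and every orbit meets every level of the moment map.

Thus $M=H/\mathbb T_{\mathbb C}$ is a smooth affine threefold, and reduction at any level gives it a Kähler form. The residue volume form of $H$ descends, so $c_1(M)=0$. Being Stein, $M$ contains no nonconstant spheres and is convex at infinity in the sense of [MS, §9.2]. The function $s=x_1x_2x_3$ descends to $M$.

For $a>0$, consider the Harvey–Lawson Lagrangian solid torus
$$Y_a=\{|x_1|^2-a=|x_2|^2=|x_3|^2,\ x_1x_2x_3\in[0,\infty)\}\subset\mathbb C^3 .$$
Choose $a,a'>0$ with $a/a'$ irrational, and reduce at the level containing $Y_a\times Y_{a'}$. Then
$$L=\big((Y_a\times Y_{a'})\cap H\big)/\mathbb T$$
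is a Lagrangian in $M$. It is the union of the solid tori $\{s\le\frac12\}$ and $\{s\ge\frac12\}$, whose meridians are the circles $\{t_1=1\}$ and $\{\sigma(t)_1=1\}$ in $\mathbb T$. For suitable $\sigma$ it is $L(p,k)$. Its Maslov class vanishes, because $c_1(M)=0$ and $H_1(L;\mathbb Q)=0$.

On a holomorphic disc, $s$ has real boundary values and is therefore constant. For $0<s<1$, the fibre and its intersection with $L$ form the pair $(\mathbb T_{\mathbb C},\mathbb T)$, which has no nonconstant discs.

The normalisation $y=(1-s,1,1)$ identifies $\{s\ne1\}$ with an open subset of $\mathbb C^3$. In this chart $L\cap\{s=0\}$ is a circle in the $x_1$-axis. By the maximum principle, every nonconstant disc with $s=0$ covers the disc $C_1$ bounded by this circle.

In the same chart, $L$ is obtained from $Y_a$ by a positive diagonal rescaling that depends smoothly on $s$, and $s$ vanishes to second order along $\partial C_1$. After a constant rescaling, the normal operator of $C_1$ is therefore $\bar\partial$ with boundary condition $\zeta w_3=\bar w_2$. Its kernel is zero, since $\zeta w_3$ has only positive Fourier modes and $\bar w_2$ only nonpositive ones. Its index is zero, so $C_1$ is regular.

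In the same way, the fibre $s=1$ contains one simple disc $C_2$, which is regular. The two areas are $\pi a$ and $\pi a'$, so $G$ is freely generated by $[C_1]$ and $[C_2]$.

The class $\beta=[C_1]+[C_2]$ is indivisible in $G$. It contains no stable disc, because $C_1$ and $C_2$ are disjoint. Only the tree with two vertices contributes to its coefficient in (3), so
$$o_\beta=N_\beta=\pm\operatorname{lk}(\partial C_1,\partial C_2).$$
The two boundaries are the cores of the two solid tori. A meridian disc of the second torus meets $\partial C_2$ once, and its boundary is homologous in the first torus to $\pm p\,\partial C_1$. Hence $o_\beta=\pm1/p$. ∎
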